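\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\def\bR{\mathbf R}\def\bT{\mathbf T}\def\bS{\mathbf S}\def\bE{\mathbf E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\T{\mathsf T}\def\fd{\mathfrak d}\def\fe{\mathfrak e}\def\ff{\mathfrak f}
\def\fs{\mathfrak s}\def\fb{\mathfrak b}\def\fh{\mathfrak h}
\def\eps{\epsilon}\def\d{\partial}\def\indc{\mathbf 1}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\avg}{avg}
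\DeclareMathOperator{\Kn}{Kn}

\begin{document}

\title[Compressible Euler limit of the Boltzmann equation]
{The Compressible Euler Limit of the Boltzmann Equation for Plane Flows and Polyatomic Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that DiPerna--Lions solutions of the Boltzmann equation converge, as the Knudsen number vanishes, to any given $C^1$ solution of the full compressible Euler system with positive density and temperature. The only hypothesis on the data is convergence in relative entropy. The result holds for cutoff Maxwell molecules whenever the velocity has more components than the position. This covers plane flows of a monatomic gas and three-dimensional flows of a model polyatomic gas. We also obtain the acoustic limit in its optimal scaling. Both limits follow from a new a priori estimate, which is a kinetic substitute for the minimum entropy principle.
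\end{abstract}

\maketitle

\section{Introduction}

This paper derives the equations of gas dynamics, including the energy equation, from global weak solutions of the Boltzmann equation.

Consider a gas with number density $F(t,x,v)\ge0$, where
\begin{equation}\label{dN}
x\in\bT^d,\qquad v=(w,z)\in\bR^d\times\bR^{N-d},\qquad 1\le d<N .
\end{equation}
At Knudsen number $\eps$ the Boltzmann equation reads
\begin{equation}\label{BE}
\T F=\frac1\eps\iint_{\bR^N\times\bS^{N-1}}(F'F'_*-FF_*)\,b\,dv_*d\omega,
\qquad \T:=\d_t+w\cdot\nabla_x .
\end{equation}
Here $F_*,F',F'_*$ are the values of $F$ at $v_*$ and at
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v'_*=v_*+((v-v_*)\cdot\omega)\omega .$$
We deal with cutoff Maxwell molecules. Thus $b$ depends only on the angle $\varphi\in[0,\pi/2]$ between $\bR\omega$ and $v-v_*$. It is bounded and a.e.\ positive, and $\int b\,d\omega=1$.

The case $d=2$, $N=3$ is the usual Boltzmann equation for plane flows. The case $d=3<N$ is the model of a polyatomic gas in which the internal degrees of freedom are extra velocity components. For $N=5$ its adiabatic exponent is $7/5$.

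We write Maxwellians as
$$M_{\rho,u,\theta}=\exp\Big(S-\frac{|v-u|^2}{2\theta}\Big),\qquad S=\log\frac{\rho}{(2\pi\theta)^{N/2}},$$
and call $S$ the \emph{level}. Up to a constant, it is minus the specific entropy. Let $u^\flat$ denote the first $d$ components of $u$. As $\eps\to0$, one expects $F$ to approach $\overline M=M_{\bar\rho,\bar u,\bar\theta}$, where
\begin{equation}\label{Euler}
\begin{aligned}
\d_t\bar\rho+\Div(\bar\rho\bar u^\flat)&=0,\\
\bar\rho(\d_t+\bar u^\flat\cdot\nabla)\bar u+(\nabla(\bar\rho\bar\theta),0)&=0,\\
(\d_t+\bar u^\flat\cdot\nabla)\bar\theta+\tfrac2N\bar\theta\Div\bar u^\flat&=0 .
\end{aligned}
\end{equation}

For smooth solutions of the Boltzmann equation, this limit was proved by Nishida \cite{Ni} and Caflisch \cite{Ca}; see also \cite{GJJ}. Bardos, Golse and Levermore \cite{BGL} proposed to start instead from the global solutions of DiPerna and Lions \cite{DPL}, using only the physical a priori bounds. Their program has succeeded in regimes close to a uniform equilibrium. Golse and Saint-Raymond obtained Leray solutions of the Navier--Stokes equations, first for Maxwell molecules \cite{GSR1} and then for hard potentials \cite{GSR2}. Saint-Raymond obtained the incompressible Euler equations \cite{SR1}.

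The compressible Euler limit has remained open in this setting \cite{SR2}. The relative entropy method of Yau \cite{Yau} produces a term which is cubic in $v$, and the entropy does not control it. The method works for isentropic models \cite{BV}, whereas the recent result \cite{Al} for the nonisothermal BGK equation is conditional. The linearized problem is open as well. The acoustic limit is known for fluctuations of size $O(\sqrt\eps)$ \cite{GL,JLM}, and is expected for all fluctuations of size $o(1)$. Jiang, Levermore and Masmoudi \cite{JLM} single out this gap as a prerequisite for the Euler limit.

We prove both limits for the gases described above, with no assumption on moments, density or temperature. Two restrictions should be stated plainly. We do not treat the case $d=N$, that is, general three-dimensional flows of a monatomic gas, nor kernels that depend on $|v-v_*|$. Also, our results concern the renormalized solutions produced by the DiPerna--Lions construction, and not every function satisfying the renormalized equation.

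\section{Formulation of the problem and main results}

\subsection{Global solutions}
Following \cite{DPL}, we divide the collision integral by $1+\rho/n$, where $\rho=\int Fdv$ and $n\ge1$. This gives
\begin{equation}\label{BEn}
\T F=\nu(G-F),\qquad \nu=\frac{\rho}{\eps(1+\rho/n)},\qquad G=\frac1\rho\iint F'F'_*\,b\,dv_*d\omega .
\end{equation}
The data for \eqref{BEn} are taken bounded, with moments of all orders and a Gaussian lower bound. The right-hand side is Lipschitz on $L^1$. Moreover $\nu\le n/\eps$, and the moments and the $L^\infty_v$ norm of $G$ are bounded by those of $F$, up to constants. Hence \eqref{BEn} has a unique global solution, and it keeps these three properties on bounded time intervals. It satisfies the local conservation laws and the local $H$ theorem. Its entropy production is $\rho\nu\fd$, where
$$\fd=\frac1\rho\int(F-G)\log F\,dv=\frac1{4\rho^2}\iiint(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}\,b\,dv\,dv_*d\omega .$$

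\begin{Def}
Let $F^{in}\ge0$ have finite mass, energy and entropy. Let $F_n$ solve \eqref{BEn}, with data that converge to $F^{in}$ in $L^1((1+|v|^2)dxdv)$ and whose entropies converge to that of $F^{in}$. A \emph{DiPerna--Lions solution} is any $F$ such that, along a subsequence, $F_n(t)\to F(t)$ weakly in $L^1$ for all $t\ge0$.
\end{Def}

By \cite{DPL}, such limits exist and are renormalized solutions of \eqref{BE}.

\subsection{The convergence theorems}
Let $H(F|M)=\iint(F\log\frac FM-F+M)\,dxdv$.

\begin{Thm}\label{TH-E}
Let $(\bar\rho,\bar u,\bar\theta)\in C^1([0,T]\times\bT^d)$ solve \eqref{Euler}, with $\bar\rho,\bar\theta>0$. There is a constant $C$ with the following property. If $F$ is a DiPerna--Lions solution of \eqref{BE} and $\gamma:=H(F^{in}|\overline M(0))+\eps\le1/C$, then
$$\sup_{0\le t\le T}H(F(t)|\overline M(t))\le\gamma\exp\big(C\sqrt{\log(1/\gamma)}\big).$$
In particular, if $H(F_\eps^{in}|\overline M(0))\to0$ as $\eps\to0$, at any rate, then $F_\eps\to\overline M$ in relative entropy, uniformly on $[0,T]$.
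\end{Thm}

\begin{Thm}\label{TH-A}
Let $M=M_{1,0,1}$ and let $\delta_\eps\to0$ at any rate. Let $F_\eps$ be DiPerna--Lions solutions with $H(F^{in}_\eps|M)=O(\delta_\eps^2)$, and set
$$(\rho_\eps,u_\eps,\theta_\eps)=\delta_\eps^{-1}\int\big(1,v,\tfrac1N|v|^2-1\big)(F_\eps-M)\,dv .$$
If these moments converge in the sense of distributions at $t=0$, then they converge at every $t\ge0$. The limit is the corresponding solution of
\begin{equation}\label{acou}
\d_t\rho+\Div u^\flat=0,\quad \d_tu+(\nabla(\rho+\theta),0)=0,\quad \d_t\theta+\tfrac2N\Div u^\flat=0 .
\end{equation}
\end{Thm}

Both theorems rest on an estimate for the part of the entropy carried by large values of $F$. For a large number $k$, define $\Psi$ and $\Gamma$ by
$$\Psi=0\ \hbox{ on }(-\infty,2k],\qquad\Psi''=k^{-1}\indc_{[2k,3k]},\qquad\Gamma(F)=\int_0^F\Psi(\log f)\,df .$$
Define a weight $g$ by $g(-\infty)=0$ and $g'(S)=k^{-1}\exp(-\dist(S,[k/2,3k])/2N)$. Given $t_*>0$, set
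$$\cD=\int_0^{t_*}\!\!\int\rho\nu\fd\,dxdt,\qquad \cB=\sum_{t\in\{0,t_*\}}\iint F\,g(\log F)\,dxdv .$$

\begin{Thm}\label{TH-K}
There are $C$ and $k_0$, depending only on $d,N,b$, with the following property. For all $\eps,n,t_*$ and $k\ge k_0$, every solution of \eqref{BEn} and every Lipschitz function $\psi(t,x)\ge0$ satisfy
\begin{multline*}
\int_0^{t_*}\!\!\iint\psi\,\T\Gamma(F)\le\frac{C\|\psi\|_\infty}{\sqrt k}(\cD+\cB)\\
+C\|\nabla_{t,x}\psi\|_\infty\int_0^{t_*}\!\!\iint(1+|v|)F\indc_{F\ge e^k}.
\end{multline*}
\end{Thm}

\subsection{Tools and notation}
Until Section \ref{S-end}, $F$ solves \eqref{BEn}. The symbols $\lesssim$, $\approx$, $c$, $C$ refer to constants depending only on $d,N,b$, unless indicated otherwise. Averages are written $\avg$. The weight $g$ satisfies
\begin{equation}\label{g}
|g''|\lesssim g'\lesssim g\lesssim1,\qquad e^{-(k-S)_+/2N}\lesssim g(S)\lesssim\indc_{S\ge k/4}+e^{-k/8N}.
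\end{equation}

Points of space-time are denoted $p$ or $y$. Functions are lifted periodically to $x\in\bR^d$, and global integrals are taken over one period. Covering lemmas will only be applied to families of sets of bounded size. One applies them on a large box and divides by the number of periods.

We often use the Remez inequality in the following form. On half of any subset of measure at least $c$ of a fixed ball, a polynomial of bounded degree is comparable in modulus to its norm.

Let $\cK=\operatorname{span}\{1,v_1,\dots,v_N,|v|^2\}$. A \emph{Killing field} is a $\cK$-valued function $q(t,x)$ with $\T q=0$. Let $q=q_0+q_1\cdot v+q_2|v|^2$ be one, and identify the coefficients in $\T q=0$. Since $d<N$, both $q_2$ and the $z$-part of $q_1$ are constant. Moreover $\nabla q_1^\flat$ is skew, $\d_tq_1^\flat+\nabla q_0=0$ and $\d_tq_0=0$. Hence Killing fields are affine in $(t,x)$.

A \emph{global Maxwellian} is a local Maxwellian $\cM$ whose logarithm is a Killing field. Its temperature is constant, $\Omega=\nabla u^\flat$ is a constant skew matrix, and
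\begin{equation}\label{GM}
(\d_t+u^\flat\cdot\nabla)u^\flat=-\theta\nabla S,\qquad(\d_t+u^\flat\cdot\nabla)S=0,\qquad\theta\nabla^2S=\Omega^T\Omega .
\end{equation}
With $|\Omega|$ the Frobenius norm, we define the local Knudsen number $\kappa$ of $\cM$ by
$$J^2=\theta|\nabla S|^2+|\Omega|^2,\qquad\kappa=J/\nu(\rho).$$

\subsection{Outline of the proof}
We multiply the relative entropy by $\bar\theta$. This exchanges the cubic energy flux for the entropy flux $wF\log F$, which is harmless where $F\le e^{3k}$. The device comes from the relative energy method for the Euler system, in which B\v rezina and Feireisl \cite{BF} combine it with a truncated entropy inequality. Truncated entropies are not monotone for the Boltzmann equation, and Theorem \ref{TH-K} replaces that monotonicity.

In the fluid regime, $\Gamma(F)$ is produced at a rate proportional to $\Psi''(S)\nabla S$ times the heat flux. The entropy production controls the heat flux. It does not control $\nabla S$ locally, as global Maxwellians show. However, \eqref{GM} says that $S$ is convex on every global Maxwellian. A weighted Korn identity turns this convexity into a global bound for $\nabla S$. (For the role of Korn's inequality in kinetic theory, see \cite{DV}.)

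Since neither density nor temperature is bounded, this must be done at every scale at once. Section \ref{S-v} contains estimates at a fixed point $(t,x)$, and Section \ref{S-l} propagates them along trajectories. Section \ref{S-r} approximates $F$ locally by global Maxwellians. Section \ref{S-k} bounds their Knudsen numbers, and Section \ref{S-h} proves Theorem \ref{TH-K}.

The hypothesis $d<N$ is used in two ways. It excludes freely expanding global Maxwellians. It also allows the temperature to be read from the dependence on $z$ along a single trajectory.

\section{Controls on the velocity dependence}\label{S-v}

In this section $(t,x)$ is fixed. By convexity,
\begin{equation}\label{GF}
\int(\sqrt G-\sqrt F)^2dv\le\tfrac14\int(G-F)\log\frac GF\,dv\le\rho\fd .
\end{equation}
For fixed $v$, polar coordinates in $v_*-v$ give
\begin{equation}\label{cov}
\iint h(v')\cos^N\!\varphi\;b\,dv_*d\omega=\iint h(v'_*)\sin^N\!\varphi\;b\,dv_*d\omega=\int h\,dv .
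\end{equation}
The same holds with the two particles exchanged. In particular, the gain term of any $h\ge0$ is at most $C\|h\|_1\|h\|_\infty$.

Let $f=F/\rho$, and regard $(v,v_*,\omega)$ as random with law $ff_*b$. Let $\xi,\xi_*,\xi',\xi'_*$ be the four values of $\log f$. Call a random variable \emph{tame} if it exceeds each $s>0$ with probability at most $Ce^{-cs}$. Since $b$ is bounded, $|\log\sin\varphi|$ and $|\log\cos\varphi|$ are tame. Hence \eqref{cov} and Markov's inequality show that
\begin{equation}\label{tame}
\max(\xi',\xi'_*)-\xi_*\ \hbox{ is tame, conditionally on }v .
\end{equation}
By symmetry, $\max(\xi',\xi'_*)-\min(\xi,\xi_*)$ is tame.

\begin{Lem}\label{L-tight}
One has $\bE|\xi-\xi_*|+\bE(N\log|v-v_*|+\xi_*)_+\lesssim1+\fd$.
\end{Lem}

\begin{proof}
The first bound follows from $2\fd=\bE(\xi+\xi_*-\xi'-\xi'_*)\ge\bE|\xi-\xi_*|-C$.

Let $f_\omega$ be the marginal of $f$ in the direction $\omega$. Polar coordinates about $v$ give
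$$\bE\big[f(v')|v'-v|^{N-1}/f_\omega(v_*\cdot\omega)\big]\lesssim1 .$$
If $\omega_1,\dots,\omega_N$ are copies of $\omega$, independent given $(v,v_*)$, then
$$\bE\Big[|\det(\omega_1,\dots,\omega_N)|\prod_jf_{\omega_j}(v_*\cdot\omega_j)\big/f(v_*)\Big]\lesssim1 .$$
Jensen's inequality, applied to both bounds, yields
$$\bE\xi'+(N-1)\bE\log|v-v_*|\le\tfrac1N\bE\xi+C .$$
Since $\bE\xi'=\bE\xi-\fd$, the variable $Y=N\log|v-v_*|+\max(\xi,\xi_*)$ satisfies $\bE Y\le C(1+\fd)$. For fixed $v$, the event $\{f_*\le f,\ Y\le-s\}$ has probability at most $Ce^{-s}$. By symmetry $-Y$ is tame, so $\bE Y_+\lesssim1+\fd$.
\end{proof}

\begin{Lem}\label{L-stab}
If $\fd$ is small enough, there is a Maxwellian $M$ of mass $\rho$ with $\int(\sqrt F-\sqrt M)^2dv\lesssim\rho\fd$.
\end{Lem}

\begin{proof}
Consider a sequence of probability densities $f$ with $\fd\to0$. By Lemma \ref{L-tight}, we may translate and dilate so that $\int f(|\log f|+\log(1+|v|))dv\lesssim1$. The sequence is then weakly compact in $L^1$, so its gain terms are strongly compact by Lions' theorem \cite{Li}. By \eqref{GF}, the sequence itself is strongly compact.

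Any limit satisfies $ff_*=f'f'_*$. Under this law, $v\cdot\omega$ is therefore independent of the component of $v$ orthogonal to $\omega$, for every $\omega$. By Kac's theorem \cite{Kac} the limit is a Maxwellian. Thus $\sqrt f$ is $L^2$-close to the square root of a Maxwellian when $\fd$ is small.

Write $\sqrt f=\sqrt M+r$ with $\|r\|_2$ minimal, so that $r\perp\sqrt M\cK$. By the spectral gap of the linearized collision operator \cite{Gr},
$$\fd^{1/2}\ge\big\|\sqrt{ff_*}-\sqrt{f'f'_*}\big\|_{L^2(b)}\ge c\|r\|_2-2\|r\|_2^2 .$$
Hence $\|r\|_2^2\lesssim\fd$. Normalizing the mass of $M$ preserves this bound.
\end{proof}

\begin{Lem}\label{L-exc}
Let $\sigma=|v|^2/2$, $\xi=\log F$ and $r=\xi+\sigma$. Suppose that $\fe=\fd+\|\sqrt F-e^{-\sigma/2}\|_2^2$ is small enough. Then
$$\int F\varpi\,dv\lesssim\fe,\qquad\varpi:=\indc_{r>1}\min\big(r,\,1+|\xi|+\log(1+|v|)\big).$$
\end{Lem}

\begin{proof}
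Let $E=\{r>1\}$, so that $\int_EF\lesssim\fe$. We keep only the collisions with $v\in E$, $|v_*|\le1$, $|r_*|\le1$ and $\varphi\in[\pi/6,\pi/3]$. For each $v$, they have measure at least $c$ for $F_*b\,dv_*d\omega$. Put
$$O=\indc_E(v')(\xi'-\min(\xi,\xi_*))_++\indc_E(v'_*)(\xi'_*-\min(\xi,\xi_*))_+ .$$
Since $FF_*(\xi'-\min(\xi,\xi_*))_+\le F'(F+F_*)$, formula \eqref{cov} gives $\int FF_*O\,b\lesssim\fe$. For fixed $|v|\ge2$, the image of $F_*b\,dv_*d\omega$ under $v'$ has density at most $C/|v|$. Hence $O'=\indc_{|v|\ge2}(\xi'+\log|v|)_+$ also satisfies $\int FF_*O'b\lesssim\fe$.

Let $L=\xi+\xi_*-\xi'-\xi'_*=r+r_*-r'-r'_*$. There are three cases.
\begin{itemize}
\item If neither outgoing velocity is in $E$, then $L\ge r-3$.
\item If exactly one is, then $L\ge\xi_++c\sigma-C-O$, because $\sigma',\sigma'_*\ge c\sigma-C$.
\item If both are, then $L\ge|\xi|-C-O$, and also $L\ge\log(1+|v|)-|\xi|-C-O-O'$ when $|v|\ge2$.
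\end{itemize}
In all cases $\varpi\lesssim1+L_++O+O'$. Finally, $FF_*L_+\lesssim FF_*+(FF_*-F'F'_*)L$.
\end{proof}

Fix $\fd_0$ small enough for both lemmas. A point $p\in(0,t_*)\times\bR^d$ is \emph{regular} if $\fd(p)\le\fd_0$. We then choose measurably a Maxwellian $M_p$ as in Lemma \ref{L-stab}, with parameters $\rho_p,u_p,\theta_p$ and level $S_p$. All other points of $\bR^{1+d}$ are \emph{irregular}, and there $M_p=0$.

At almost every point of the slab there are $v_0$, $s_0$ and a function $\fs(v)\ge0$ such that
\begin{equation}\label{env}
F\lesssim e^{\fs}\rho\,s_0^{-N}\Big(1+\frac{|v-v_0|}{s_0}\Big)^{-4N-10},\qquad\int F\fs\,dv\lesssim\rho\fd .
\end{equation}
At an irregular point, take for $v_0$ a typical value of $v_*$ in Lemma \ref{L-tight}, and $s_0=f(v_0)^{-1/N}$. At a regular point, take $v_0=u_p$ and $s_0=\sqrt{\theta_p}$, and apply Lemma \ref{L-exc}. Indeed, one can take $\fs=0$ where $r\le1+\sigma/2$, and $\fs\lesssim\varpi$ elsewhere.

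\section{Controls along free trajectories}\label{S-l}

\subsection{Local units}
Equip the set of Maxwellians with the Riemannian metric $(d\log\rho)^2+(d\log\theta)^2+|du|^2/\theta$. This metric is invariant under multiplication by constants and under translations and dilations of $v$. The function $S$ is Lipschitz for it, and $\log\nu$ is $1$-Lipschitz. Put
$$\delta(y,p)=\min(1,\dist(M_y,M_p)),$$
with $\delta=1$ if either point is irregular.

Using a maximal net, partition the Maxwellians into cells of diameter at most $1/200$, with centers $M_i$. The \emph{units of the cell $i$} are obtained by a Galilean transformation and by rescaling $t,x,v,F$. They preserve $\T$ and make $M_i=e^{-|v|^2/2}$ and $\nu(\rho_i)=1$. The units of a regular point $y$ are those of the cell of $M_y$, with origin at $y$. In these units let
$$C(y,h)=\{|t|<h,\ |x|<h\}.$$
On the set of regular points we use the measure
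$$d\mu(y)=g(S_y)\rho_y\nu_y\,dy .$$
It is finite because $\nu\le n/\eps$. Points whose Maxwellians are at bounded distance have comparable units and comparable densities of $\mu$. We use this without comment when applying Fubini's theorem.

\subsection{Optical time}
A \emph{line} $\ell$ is a trajectory $t\mapsto(t,x+tw)$ together with its velocity $w$, and $d\ell=dxdw$. Its \emph{optical time} is defined by $ds=\nu\,dt$. Thus $d\ell\,ds=\nu\,dp\,dw$ and $\d_sF=G-F$. By convention, a line spends an infinite optical time at each of its end points $t=0$ and $t=t_*$. These end points are irregular.

Write $\|\cdot\|_w$ for the norm of $L^2(dz)$ at fixed $w$. Given $\Lambda\ge100$, set
\begin{align*}
e(p,w)&=\|\sqrt G-\sqrt F\|_w^2+\|\sqrt F-\sqrt{M_p}\|_w^2,\\
\osc(p,w)&=\sup\nolimits_{p'}\|\sqrt{F(p')}-\sqrt{M_p}\|_w^2,
\end{align*}
where $p'$ runs over the points of the line within optical distance $\Lambda$ of $p$. We have $|\d_sF|\le(\sqrt G-\sqrt F)^2+2\sqrt F|\sqrt G-\sqrt F|$. So the squared oscillation of $\sqrt F$ on an interval of length $2\Lambda$ is at most $C_\Lambda\int(\sqrt G-\sqrt F)^2ds$. Therefore
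\begin{equation}\label{osc}
\iint\nu(e+\osc)\,dp\,dw\le C_\Lambda\cD .
\end{equation}

For $y$ regular and any line $\ell$, let $\tau_y(\ell)$ be the time that $\ell$ spends in $\{\delta(y,\cdot)\ge1/20\}$ during $|t|\le2\Lambda$, in the units of $y$. Outside that set $\nu\ge0.9$. So if $\tau_y(\ell)<1$, every point within optical distance $\Lambda$ of $\ell\cap\{|t|\le1\}$ lies in this time window. Considering separately the case $\tau_y(\ell)\ge1$, we obtain:
\begin{equation}\label{obs}
\parbox{0.82\textwidth}{among the points within optical distance $\Lambda$ of $\ell\cap\{|t|\le1\}$, the regular ones with $\delta(y,\cdot)\ge1/20$ and $\rho\lesssim\rho_y$ have optical measure at most $C_\Lambda\tau_y(\ell)$.}
\end{equation}

\subsection{A stopping rule}
Call a pair of points \emph{hidden} if one of them is outside the slab, or if their optical distance along the line joining them exceeds $50$. Consider the pairs in $C(y,h)^2$ with $|t-t'|>h/2$, and let $X(y,h)$ be the proportion of them that are hidden. Let
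$$\beta(y,h)=\avg_{C(y,h)}\delta(y,\cdot)^2 .$$
Both quantities are continuous in $h$, and tend to $0$ with $h$ for a.e.\ regular $y$.

Fix a small $\delta_1>0$. If $\beta+X$ reaches $\delta_1$ at some $h\le10$, we call $y$ \emph{stopped} and let $h(y)$ be the first such $h$. Otherwise $y$ is \emph{calm} and $h(y)=10$. Define
$$\cA=\mu(\hbox{stopped})+\int_{\rm calm}\avg_{C(y,1)^2}\delta(p,p')^4\,d\mu(y)<\infty .$$

\begin{Lem}\label{L-chain}
For $\zeta\in\bR^{1+d}$, read in the units of $y$,
$$\mu\{y:\delta(y,y+\zeta)\ge1/20\}\lesssim(1+|\zeta|)^4\cA .$$
\end{Lem}

\begin{proof}
Let $\phi_i(p)=(1-100\dist(M_p,\hbox{cell }i))_+$, with $\phi_i=0$ at irregular points. The points $y$ of the cell $i$ under consideration have volume at most
$$\|\phi_i(\cdot+\zeta)-\phi_i\|_4^4\lesssim(1+|\zeta|)^4\avg_{|\zeta'|<1/10}\|\phi_i(\cdot+\zeta')-\phi_i\|_4^4 .$$
On the right, by symmetry, it suffices to consider pairs $(p,p+\zeta')$ with $\phi_i(p)\ne0$. If $p$ is stopped, bound the integrand by $1$. If $p$ is calm, half of the points $y$ within $1/10$ of $p$ have $\delta(p,y)<1/100$, and the pair lies in $C(y,1)^2$ for each of them. Apply Fubini's theorem and sum over $i$.
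\end{proof}

Given $V$ and $K$, say that $p'$ is \emph{far} from a regular point $p$ if $p'$ is irregular or $\dist(M_p,M_{p'})>K$. In the units of $p$, let
$$\ff(p)=\int_{|w|\le V}\big|\{s':\ |s'-s|\le\Lambda,\ p'\hbox{ is far from }p\}\big|\,dw .$$
Here $s,s'$ are the optical times of $p,p'$ on the line through $p$ with velocity $w$.

\begin{Lem}\label{L-far}
For fixed $V$ and $\Lambda$, one has $\int\ff\,d\mu\le C_{V,\Lambda}(\cD+\cB)+o(1)\cA$ as $K\to\infty$.
\end{Lem}

\begin{proof}
With constants depending on $V,\Lambda$, we must integrate $g(S_p)\|\sqrt{M_p}\|_w^2$ over far pairs, for the measure $d\ell\,ds\,ds'$. The pairs with $\osc(p,w)\ge c\|\sqrt{M_p}\|^2_w$ contribute $O(\cD)$ by \eqref{osc}. So do those with $p'$ inside the slab and $e(p',w)\ge c\|\sqrt{M_p}\|_w^2$. We discard both kinds.

If $p'$ is an end point, then $g(S_p)\|\sqrt{M_p}\|_w^2\lesssim\int Fg(\log F)(p')\,dz$. These pairs contribute $O(\cB)$.

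In the remaining pairs, $M_p$ and $M_{p'}$ are close as Gaussians in $z$. Hence $\theta_{p'}\approx\theta_p$, the $z$-components of $u_p$ and $u_{p'}$ differ by $O(\sqrt{\theta_p})$, and
$$\rho_{p'}e^{-\sigma'}\approx\rho_p,\qquad\sigma':=|w-u_{p'}^\flat|^2/2\theta_{p'} .$$
Since the pair is far, $\sigma'\ge\sigma(K)$, where $\sigma(K)\to\infty$. In particular $\rho_{p'}\ge\rho_p$ and $S_{p'}\ge S_p$. Integrate first in $s$, using \eqref{obs} at $p'$. The contribution is at most
$$C\int d\mu(p')\int_{\sigma'\ge\sigma(K)}e^{-\sigma'}\tau_{p'}(\ell)\,dw ,$$
which is $o(1)\cA$ by Lemma \ref{L-chain}.
\end{proof}

\section{Local approximation by global Maxwellians}\label{S-r}

\begin{Prop}\label{P-rig}
Let $\delta_1$ be small enough. For each $R\ge10$ there are $V,\Lambda$ such that, for every $K$, there are functions $E_i\ge0$ on $\bR^{1+d}$ with the following properties. First,
\begin{equation}\label{E}
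\cE:=\sum_ig(S_i)\rho_i\nu_i\int E_i\,dp\le C_{R,K}\cD+C_R\int\ff\,d\mu .
\end{equation}
Second, for a.e.\ $y$ in the cell $i$, with $h=h(y)$, there is a global Maxwellian $\cM_y$ within $C\delta_1^{1/2}$ of $M_y$ on $C(y,h)$, such that
\begin{equation}\label{rig}
\avg_{C(y,Rh)}\varrho_y^2+\big(X(y,h)-\delta_1/4\big)_+\le\avg_{C(y,Rh)}E_i .
\end{equation}
Here $\varrho_y(p)=\min(1,\dist(M_p,\cM_y(p)))$, and $\varrho_y=1$ at irregular points.
\end{Prop}

\begin{proof}
Take $V=2R+2$ and use the units of the cell. Let $W_i(p)$ be the set of $|w|\le V$ such that $\|\sqrt{F(p)}-\sqrt M\|_w\le\frac14\|\sqrt M\|_w$ for some $M$ with $\dist(M,M_i)\le1$. Define, inside the slab,
\begin{align*}
E'_i(p)&=\indc_{\dist(M_p,M_i)\le K+1}\int(e+\osc)\,dw+\indc_{\rho(p)\ge c_R}\int_{W_i(p)}e\,dw,\\
E''_i(p)&=\indc_{\dist(M_p,M_i)\le1}\ff(p).
\end{align*}
For bounded $w$, a Gaussian in $z$ determines the Maxwellian up to a bounded distance. So each $(p,w)$ is counted in at most $C_R$ sets $W_i(p)$. By \eqref{osc}, $E_i=C_{R,K}E'_i+C_RE''_i$ satisfies \eqref{E}.

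Rescale so that $Q=C(y,h)$ is the unit cylinder, and put $Q'=RQ$.

\smallskip\noindent\underline{\it Step 1: construction of $\cM_y$.}
Let $\cP$ be the set of pairs in $Q^2$ with $|t-t'|>1/2$. Let $A$ be the set of $p\in Q$ such that $\delta(y,p)\le\delta_1^{1/6}$ and at most a proportion $\delta_1^{1/3}$ of the partners of $p$ are hidden. Then $|Q\setminus A|\lesssim\delta_1^{2/3}$.

Let $q(p)=\log(M_p/M_y)\in\cK$, and let $\bar q$ be its $L^2(A)$ projection on the Killing fields. Then $|\bar q|\lesssim\delta_1^{1/2}$ on $Q$. We set $\cM_y=M_ye^{\bar q}$.

Apply Lemma \ref{L-Korn} to $f=(q-\bar q)\indc_A$. The pairs that are hidden or not in $A^2$ contribute at most $C\delta_1^{1/3}\|f\|_2^2$, which is absorbed. For the other pairs $\bar q$ cancels, and the integrand is at most
$$C\|\sqrt{M_p}-\sqrt{M_{p'}}\|_w^2\lesssim\osc(p,w)+e(p',w).$$
Thus
\begin{equation}\label{st1}
\int_A\varrho_y^2\lesssim\int_QE'_i .
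\end{equation}

\noindent\underline{\it Step 2: extension to $Q'$.}
Constants may now depend on $R$. The Remez inequality gives the following. If $W\subset\{|w|\le V\}$ has measure at least $c'$, then for $p'\in Q'$
\begin{equation}\label{rem}
\varrho_y(p')^2\le C_{c'}\int_W\|\sqrt{M_{p'}}-\sqrt{\cM_y(p')}\|_w^2\,dw .
\end{equation}

Let $B=Q'\cap\{\varrho_y>1/10\}$. Consider the pairs $(p,p')\in A\times Q'$ with $|t-t'|>1/2$. Their velocities satisfy $|w|\le V$. Call a pair \emph{blocked} if its segment leaves the slab or spends an optical time at least $1$ in $B$. Let $Y$ be the measure of the blocked pairs. Since $\nu\le C_R$ on $Q'\setminus B$, we can choose $\Lambda=\Lambda(R)$ so that no segment in $Q'$ spends an optical time more than $\Lambda-1$ outside $B$.

As $\cM_y$ is constant along lines, an unblocked pair satisfies
\begin{equation}\label{unb}
\|\sqrt{F(p')}-\sqrt{\cM_y(p')}\|_w^2\lesssim\osc(p,w)+\varrho_y(p)^2 .
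\end{equation}
Suppose that half of the partners of $p'$ are unblocked, and let $I(p')$ be the integral over them of the right-hand side. If $I(p')$ is small, there is a set $W$ of measure at least $c$ on which the left-hand side is $O(I(p'))$. Then $W\subset W_i(p')$ and $\rho(p')\ge c_R$, so \eqref{rem} gives $\varrho_y(p')^2\lesssim I(p')+E'_i(p')$. If $I(p')$ is not small, this bound is trivial. The other points $p'$ have measure $O(Y)$. With \eqref{st1},
\begin{equation}\label{st2}
|B|\lesssim\int_{Q'}\varrho_y^2\lesssim\int_{Q'}E'_i+Y .
\end{equation}

\noindent\underline{\it Step 3: blocked pairs.}
By the choice of $\Lambda$,
$$Y\lesssim\int_Adp\int_{|w|\le V}dw\int_{|s'-s|\le\Lambda}\indc_B(p')\,ds' .$$
The points $p'$ that are far from $p$ contribute at most $\int_QE''_i$. At the others $ds'\le C_Kdt'$, and \eqref{unb} holds.

Fix $\lambda>0$. The triples $(p,w,s')$ with $\|\sqrt{M_{p'}}-\sqrt{\cM_y(p')}\|_w>\lambda$ contribute at most $C_K\lambda^{-2}\int_{Q'}E'_i$, by \eqref{unb} and \eqref{st1}. For each $p'\in B$, the remaining velocities $w$ have measure tending to $0$ with $\lambda$, uniformly, by \eqref{rem}. So for $\lambda=\lambda(R,K)$ their contribution is an arbitrarily small multiple of $|B|$. It is absorbed by \eqref{st2}, and
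$$Y+\int_{Q'}\varrho_y^2\le\int_{Q'}(C_{R,K}E'_i+C_RE''_i).$$

Finally, $h\le10$, so a segment in $Q$ spends an optical time at most $40$ outside $B$. A hidden pair with one end in $A$ is therefore blocked. Hence $X\le CY+C|Q\setminus A|^2\le CY+\delta_1/4$, with $C$ independent of $R$.
\end{proof}

We write $\kappa_y$ for the local Knudsen number of $\cM_y$, and $\Kn(y)=\kappa_y(y)$. Let $\eta>0$ be small, depending on $R$ only. Call a regular point $y$ \emph{exceptional} if the right-hand side of \eqref{rig} exceeds $\eta$, or if $\varrho_y(y)>\eta^{1/4}$. Let $\cU$ be the set of exceptional points. In the rest of this section, $o(1)$ refers to $\eta\to0$ with $R$ fixed.

\begin{Lem}\label{L-prop}
{\rm(a)} One has $\mu(\cU)\le C_{R,\eta}\cE$.

{\rm(b)} Let $y\notin\cU$ and $h=h(y)$. The following holds for $y'\in C(y,Rh)$ outside a set of relative measure $o(1)$. One has $\varrho_y(y')=o(1)$, and $\varrho_y^2$ has average $o(1)$ on every $C(y',h')\subset C(y,Rh)$. If also $y'\notin\cU$ and $C(y',h(y'))\subset C(y,Rh)$, then
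$$h(y')\,|\Kn(y')-\kappa_y(y')|=o(1).$$
\end{Lem}

\begin{proof}
We first compare two global Maxwellians on a cylinder. Suppose that the first is bounded in the units of that cylinder, and that on a fixed proportion of it the truncated distance between them is small in quadratic mean. By the Remez inequality, the coefficients of their logarithms differ by at most a constant times this quadratic mean. Part (b) follows from this remark and from the maximal inequality for $\varrho_y^2\indc_{C(y,Rh)}$.

For (a), the maximal inequality for $E_i$ handles the first condition. Consider the remaining exceptional points of the cell $i$. The Besicovitch selection gives cylinders $C_j=C(y_j,Rh(y_j))$ of bounded overlap, such that each of these points $y$ lies in some $C_j$ with $h(y)\le2h(y_j)$.

Suppose that the maximal function of $\varrho_{y_j}^2\indc_{C_j}$ is at most $\eta$ at $y$. Comparing $\cM_y$ and $\cM_{y_j}$ on $C(y,h(y))\cap C_j$ gives $\varrho_y(y)\le C_R\eta^{1/2}$, for a.e.\ such $y$. This is a contradiction. Hence the points considered have volume at most $C\eta^{-1}\sum_j\int_{C_j}\varrho_{y_j}^2\lesssim\eta^{-1}\int E_i$.
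\end{proof}

By \eqref{GM}, the first derivatives of the parameters of a global Maxwellian are of size $\kappa$ in its own units, and the second derivatives are $O(\kappa^2)$. On a cylinder of radius $h\le c/\kappa$, its distance to its central value is therefore $O(h\kappa)$, and is comparable to $h\kappa$ in quadratic mean.

If $y\notin\cU$ is stopped, then $\beta(y,h(y))\ge\delta_1/2$ by \eqref{rig}. Hence $h(y)\Kn(y)\approx\delta_1^{1/2}$. We now fix $\delta_1$, and fix $\kappa_0>0$ such that
\begin{equation}\label{k0}
\Kn(y)\ge4\kappa_0\quad\hbox{for every stopped }y\notin\cU .
\end{equation}
The last assertion of Lemma \ref{L-prop} then gives $\Kn(y')=(1+o(1))\kappa_y(y')+o(1)$.

\subsection*{A partition of unity}
Let $\cG$ be the set of calm points outside $\cU$. For $y,y'\in\cG$, write $y\sim y'$ if $C(y,1)$ meets $C(y',1)$ and $\delta(y,y')\le1/4$. In that case $C(y',1)\subset C(y,10)$, and calmness forces $\delta(y,y')\lesssim\delta_1^{1/2}$. So $\sim$ is an equivalence relation among the centers whose unit cylinders contain a given point. There may be many classes, which correspond to flows at different scales.

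In the units of $y$, let $|\cM_y-\cM_{y'}|$ be the distance between the coefficients of the logarithms, and set
$$e_y^2=\int_{C(y,10)}\varrho_y^2\,dp+\int_{y'\sim y}|\cM_y-\cM_{y'}|^2dy' .$$
By \eqref{rig} and the comparison in the last proof,
\begin{equation}\label{ey}
\int_\cG e_y^2\,d\mu\le C_R\cE .
\end{equation}

Let $\phi_y$ be a fixed smooth bump function in the units of $y$, supported in $C(y,1)$ and equal to $|C(y,1)|^{-1}$ on $C(y,1/2)$. On $C(y,1)$ put
$$\Sigma_y=\int_{y'\sim y}\phi_{y'}\,dy',\qquad Z_y=\chi_0(\Sigma_y),\qquad\zeta_y=\phi_yZ_y/\Sigma_y .$$
Here $\chi_0$ is smooth, with values in $[0,1]$, and equals $0$ on $[0,c_1/2]$ and $1$ on $[c_1,\infty)$. We take $c_1$ so small that $Z_y(p)=1$ whenever a quarter of the points $y'$ within $1/10$ of $p$ lie in $\cG$ and satisfy $\delta(y,y')\le1/10$.

The functions $\Sigma_y,Z_y$ depend only on the class of $y$, and $\int_{y'\sim y}\zeta_{y'}dy'=Z_y$. Hence any family of space-time vector fields $\mathsf V_y$ satisfies
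\begin{equation}\label{glue}
\begin{aligned}
\int_\cG dy\int\nabla_{t,x}\zeta_y\cdot\mathsf V_y
&=\iint_{y\sim y'}dy\,dy'\int\zeta_{y'}\nabla_{t,x}\zeta_y\cdot(\mathsf V_y-\mathsf V_{y'})\\
&\quad+\int_\cG dy\int\big((1-Z_y)\nabla_{t,x}\zeta_y+\zeta_y\nabla_{t,x}Z_y\big)\cdot\mathsf V_y .
\end{aligned}
\end{equation}
The last term involves only the set $\d\cG$ of centers with $Z_y\not\equiv1$. If $y\in\d\cG$, a fixed proportion of $C(y,2)$ consists of points $y'\notin\cG$ with $\delta(y,y')\le1/10$. If moreover $\Kn(y)\le2\kappa_0$, most of these are exceptional, by Lemma \ref{L-prop}(b) and \eqref{k0}. Therefore
\begin{equation}\label{bdG}
\mu(\d\cG)\lesssim\mu(\cU)+\mu(\hbox{stopped}),\qquad\mu(\d\cG\cap\{\Kn\le2\kappa_0\})\lesssim\mu(\cU).
\end{equation}

\section{Control of the local Knudsen number}\label{S-k}

\begin{Prop}\label{P-main}
One can choose $R$, then $\eta$, then $K$, depending only on $d,N,b$, so that
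$$\cA+\cE+\int\ff\,d\mu+\int_\cG g'(S_y)\Kn(y)^2\rho_y\nu_y\,dy\lesssim\cD+\cB .$$
\end{Prop}

With a small constant $\kappa_1$ fixed below, define three sets of regular points outside $\cU$:
$$\cN=\{\Kn\ge\kappa_0/4\},\qquad\cT=\{\kappa_1\le\Kn<\kappa_0/4\},\qquad\cS=\cN\cap\{\rho\ge n/3\}.$$
The first lemma says that a rarefied region lies next to a much denser one.

\begin{Lem}\label{L-asc}
Let $m$ be large, $R=Cm$, and $\eta$ small depending on $m$. Then
$$\mu(\cN)\lesssim m^C\big(e^{-m}\mu(\cN)+\mu(\cT\cup\cU)\big),\qquad\mu(\cS)\lesssim m^Ce^{-m}\mu(\cN\cup\cT\cup\cU).$$
\end{Lem}

\begin{proof}
Let $y\in\cN$, and rescale its units so that $h(y)=1$. Then $\cM_y$ has $J(0)\approx1$. Choose a unit vector $\mathbf e$ such that
$$\nabla S(0)\cdot\mathbf e\ge0,\qquad\nabla S(0)\cdot\mathbf e+|\Omega\mathbf e|\gtrsim J(0).$$
By \eqref{GM}, $S$ is convex and increasing along the ray $\{0\}\times\bR_+\mathbf e$, and $J\ge c_0J(0)$ there. The level $S(0)+m$ is reached at a point $p_1$ with $|p_1|\lesssim m$. Set $\kappa_1=c_0\kappa_0/100$.

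If $\kappa_y(p_1)\ge2\kappa_1$, take as \emph{target} the ball of radius $cm^{-2}$ about $p_1$. Otherwise, take the ball of the same radius about a point of $[0,p_1]$ where $\kappa_y=2\kappa_1$. If $y\in\cS$ we are in the first case, because $\nu$ can increase along the ray by a factor $5$ at most.

Apply Lemma \ref{L-prop}(b) to the points $y'$ of the target. There $J\gtrsim1$, so $\beta(y',\cdot)$ exceeds $\delta_1$ on a cylinder of duration $O(1)$ and diameter $O(m)$. Thus $C(y',h(y'))$ lies in the cylinder of radius $R$, and $\Kn(y')$ is close to $\kappa_y(y')$. In the first case, half of the target lies in $\cN\cup\cT\cup\cU$, and $\mu$ has density there at least $ce^m$ times its density at $y$. In the second case, half of the target lies in $\cT\cup\cU$, and the ratio of the densities is at least $c$.

In each cell, cover $\cN$ (or $\cS$) by a Besicovitch family of cylinders $C(y,Rh(y))$. Each contains its target and has at most $m^C$ times its volume. At the target points used, $\theta\approx\theta_y$, $|S-S_y|\lesssim m$ and $|u-u_y|\lesssim m\sqrt\theta$. So each of them is used by at most $m^C$ cells. Summation gives both inequalities.
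\end{proof}

\begin{Lem}\label{L-wK}
With $C$ independent of $R,\eta,K$,
$$\int_{\cG\setminus\cN}(g\Kn^4+g'\Kn^2)\rho\nu\,dy\le C_{R,\eta}\cE+C\mu(\cS).$$
\end{Lem}

\begin{proof}
\underline{\it Step 1: a weight.}
For a global Maxwellian let
$$\iota=\kappa^2/\kappa_0^2,\qquad\lambda(\iota)=(1-\iota)_+^3,\qquad\Upsilon=\frac\rho\nu\,g(S)\lambda(\iota).$$
Put $P=\Upsilon|\Omega|^2+\theta\nabla S\cdot\nabla\Upsilon$ and $\vartheta=\rho\nu'(\rho)/\nu=(1+\rho/n)^{-1}$. By \eqref{GM},
$$\frac\nu\rho P=g\lambda|\Omega|^2+\big(g'\lambda+(1-\vartheta)g\lambda+2\vartheta g\iota|\lambda'|\big)\theta|\nabla S|^2-g\iota|\lambda'|\frac{2\theta|\Omega\nabla S|^2}{J^2}.$$
Since $\Omega$ is skew, $2|\Omega\nabla S|^2\le|\Omega|^2|\nabla S|^2$. So the last fraction is at most $\min(\theta|\nabla S|^2,J^2/4)$. Also, $\iota|\lambda'|\le\lambda$ for $\iota\le1/4$. Hence, if $\vartheta\ge2/3$ or $\iota\le1/4$,
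$$P\gtrsim P^+:=\frac\rho\nu\Big(g\lambda|\Omega|^2+\big(g'\lambda+(1-\vartheta)g\lambda+g\iota|\lambda'|\big)\theta|\nabla S|^2\Big).$$

Let $\Upsilon_y,P_y,P_y^+$ be these quantities for $\cM_y$, where $y\in\cG$. On $C(y,1)$, both $\log\rho$ and $\log\kappa_y$ vary by $O(\delta_1^{1/2})$. So $P_y\gtrsim P^+_y$ there unless $y\in\cS$, and $\Upsilon_y=0$ there if $\Kn(y)>2\kappa_0$.

We work in the units of $y$. The function $\Upsilon_y$ is transported by the velocity of $\cM_y$, so
\begin{equation}\label{u1}
\Upsilon_y|\Omega|+|\nabla_{t,x}\Upsilon_y|\lesssim(gP^+_y)^{1/2}.
\end{equation}
The derivative of $\Upsilon$ with respect to the coefficients of $\log\cM$ is $O(g'\lambda+(1-\vartheta)g\lambda+g|\lambda'|J)$, and its second derivative is $O(g)$. Thus, for $y'\sim y$,
\begin{equation}\label{u2}
|\Upsilon_{y'}-\Upsilon_y|\,|\nabla S|\lesssim|\cM_y-\cM_{y'}|(gP_y^+)^{1/2}+g|\cM_y-\cM_{y'}|^2 .
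\end{equation}
Here it is essential that $\rho/\nu$ does not depend on the temperature.

\smallskip\noindent\underline{\it Step 2: Korn's identity.}
Let $U_y$ be the field $u^\flat$ of $\cM_y$, and define
$$\tilde u=\Sigma_y^{-1}\int_{y'\sim y}\phi_{y'}U_{y'}\,dy',\qquad\cJ=\big(\Div\tilde u,\ \tilde u\Div\tilde u-\d_t\tilde u-\tilde u\cdot\nabla\tilde u\big).$$
These fields depend only on the class of $y$. On the support of $\zeta_y$ they are smooth, and $\tilde u-U_y=O(e_y)$ in $C^1$. By \eqref{GM},
\begin{gather*}
\cJ=(0,\theta\nabla S)+O(e_y),\\
\Div_{t,x}\cJ=(\Div\tilde u)^2-\operatorname{trace}\big((\nabla\tilde u)^2\big)=|\Omega|^2+O(e_y|\Omega|+e_y^2).
\end{gather*}

Integrate the identity $\int\Div_{t,x}(\zeta_y\Upsilon_y\cJ)\,dp=0$ over $y\in\cG$. By \eqref{u1}, the terms in which $\zeta_y$ is not differentiated equal
$$\zeta_y\big(P_y+O(e_y(gP_y^+)^{1/2}+ge_y^2)\big).$$
To the remaining term apply \eqref{glue}, with $\mathsf V_y=\Upsilon_y\cJ$. In the double integral, exchange the names of $y,y'$ and use \eqref{u2}. This gives an error of the same form, again with the factor $\zeta_y$. The boundary term in \eqref{glue} is $O(\mu(\cU))$ by \eqref{bdG}. Young's inequality now gives
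$$\int_\cG dy\int\zeta_yP^+_y\,dp\lesssim\int_\cG e_y^2\,d\mu+\mu(\cU)+\mu(\cS).$$
For $y\in\cG\setminus(\cN\cup\d\cG)$, the inner integral is at least $c(g\Kn^4+g'\Kn^2)\rho_y\nu_y$. We conclude by \eqref{ey}, \eqref{bdG} and Lemma \ref{L-prop}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-main}]
Lemma \ref{L-wK} gives $\mu(\cT)\le C_{R,\eta}\cE+C\mu(\cS)$. Combine this with Lemma \ref{L-asc}, and fix $m$ so large that $m^{2C}e^{-m}$ is small. This fixes $R,V,\Lambda,\eta$. Since $\mu$ is finite, we obtain $\mu(\cN\cup\cT\cup\cU)\lesssim\cE$.

Stopped points lie in $\cN\cup\cU$. For $y\in\cG$, the average of $\delta^4$ over $C(y,1)^2$ is $O(\Kn(y)^4+e_y^2)$, and $\Kn(y)\lesssim1$. By Lemma \ref{L-wK} again,
$$\cA+\int_\cG g'\Kn^2\rho\nu\,dy\le C\cE,$$
with $C$ independent of $K$. On the other hand, \eqref{E} and Lemma \ref{L-far} give
$$\cE+\int\ff\,d\mu\le C_K(\cD+\cB)+o(1)\cA\quad\hbox{as }K\to\infty .$$
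It remains to fix $K$ large.
\end{proof}

\section{Proof of Theorem \ref{TH-K}}\label{S-h}

Put $a=1/k$. Near equilibrium, $\int(G-F)\Psi(\log F)\,dv$ contains a term of order $a\rho\sqrt\fd$. We isolate this term by means of a corrector, and then integrate it by parts along lines.

\subsection{The corrector}
Given a Maxwellian $\cM$ of level $S$, write
$$\sigma=|v-u|^2/2\theta,\qquad\xi=\log F-S,\qquad r=\xi+\sigma=\log(F/\cM).$$
Let $A_0(S)-A_1(S)\sigma$ be the projection of $\Psi(S-\sigma)$ on $\cK$ in $L^2(\cM dv)$. Explicitly, $A_1$ is the mean of $\Psi'(S-s)$ for the probability density proportional to $s^{N/2}e^{-s}$ on $\bR_+$, and $A_0-\frac N2A_1$ is the $\cM$-mean of $\Psi(S-\sigma)$. Put $\Psi_S(\xi)=\Psi(S+\xi)-A_0-A_1\xi$. Then $A_1\ge0$, and
\begin{equation}\label{reg}
-C_0a\le\Psi_S(\xi)\le C_0a(1+\xi^2),\qquad|A_0'-A_1|+|A_1'|\lesssim ae^{-(S-3k)_+/2}.
\end{equation}
For the lower bound, average the tangents to $\Psi$ at $S-s$ against the above density. The other bounds follow from Taylor's formula. Define
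$$\fb=\Psi_S(\xi)+C_0a(8-7r),\qquad c^+=\fb_+\indc_{\xi\le2},\qquad c^0=c^+-8C_0a\indc_{r\le1}.$$
We have $\fb\ge0$ for $r\le1$, and $\fb<0$ for $\xi=2$. So $c^+$ is continuous. At $F=\cM$,
\begin{equation}\label{orth}
c^0=\Psi_S(-\sigma)\ \hbox{ is $\cM$-orthogonal to all polynomials of degree at most }3 .
\end{equation}

In units where $\cM=e^{-\sigma}$, one has $c^+\lesssim a(1+\xi^2)$, and $|v|\lesssim1+|\xi|$ on the support of $c^0$. Hence $F|c^0|+\int_0^F|c^0|\lesssim a\Phi(F)$, where
$$\Phi(f)=\sum_{j\ge1}j^2\min(f,e^{-j/2})\indc_{|v|\le Cj}.$$

\begin{Lem}\label{L-pt}
{\rm(a)} At every point, $\int(G-F)\Psi(\log F)\,dv\le Ca\rho$.

{\rm(b)} At a regular point with $S_p\le2k-2$, this integral is at most $Ca\rho\fd$.

{\rm(c)} Let $p$ be regular, $\varrho=\dist(M_p,\cM)\le1$, and $0\le\pi(v)\le1$. In units where $\cM=e^{-\sigma}$,
$$\int(G-F)\big(\Psi(\log F)-\pi c^0\big)dv\le Ca\Big(\fd+\varrho^2+\int(1-\pi)\Phi(F+G)\,dv\Big).$$
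\end{Lem}

\begin{proof}
Let $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$. Then
$$\int(G-F)\phi\,dv=\frac1{2\rho}\iiint(FF_*-F'F'_*)_+\,\Delta\phi\;b .$$
So only collisions with $\xi'+\xi'_*<\xi+\xi_*$ matter. If $\phi$ is nondecreasing in $\xi$, we may raise $\xi',\xi'_*$ until their sum is $\xi+\xi_*$. We raise the smaller one first, so that a raised value never exceeds $(\xi+\xi_*)/2$. Since $0\le\Psi''\le a$, this gives
\begin{equation}\label{over}
\Delta\Psi\le aO(O+|\xi-\xi_*|),\qquad O=\big(\max(\xi',\xi'_*)-\max(\xi,\xi_*)\big)_+ .
\end{equation}
When $O>0$, the second factor is $\max(\xi',\xi'_*)-\min(\xi,\xi_*)$, which is tame. This proves (a).

For (c), we may assume that $\fe=\fd+\varrho^2$ is small, since the left-hand side is at most $Ca$ by (a). Because $\int(G-F)\,dv=0$,
$$\int\pi\indc_{r\le1}(G-F)\le\int_{r>1}F+\int_{r\le1}(1-\pi)F\lesssim\fe+\int(1-\pi)\Phi(F).$$
It remains to treat $\phi=\Psi-\pi c^+$. The function $\phi_1=\Psi-\fb$ is a positive multiple of $\xi$ plus an element of $\cK$. For $\xi\le2$ we have $\Psi-c^+=\min(\Psi,\phi_1)$. So $\phi$ is nondecreasing in $\xi$.

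Call a velocity \emph{ordinary} if $\xi\le2$ and either $c^+>0$ or $r\le1+|\xi|$. Otherwise call it \emph{wild}. A wild velocity has $c^+=0$ and $1+|\xi|\lesssim\varpi$. An ordinary one has $|v|\lesssim1+|\xi|$ and $\phi\ge\phi_1-Ca\varpi$.

\smallskip\noindent\underline{\it Case 1: an incoming velocity is wild.}
Call it $v$; if both are wild, take the one with the larger $\xi$. Then $\Delta\phi\le\Delta\Psi+c^+(v_*)$. Either $\xi\ge\xi_*$, or $\xi<\xi_*\le2$. In both cases \eqref{over} gives $\Delta\Psi\le aO_1(O_1+|\xi|+2)$, where $O_1$ is the positive part of the variable in \eqref{tame}. Moreover $\int Fc^+\lesssim a$. Integrating at fixed $v$ first, we get a contribution at most $Ca\int F\varpi\lesssim a\fe$, by Lemma \ref{L-exc}.

\smallskip\noindent\underline{\it Case 2: both are ordinary.}
Raise $\xi',\xi'_*$ as above. Then $\Delta\phi_1=0$, and values above $2$ have not been modified. At an outgoing velocity, $\phi\le\phi_1+(1-\pi)c^++Ca\xi^2\indc_{\xi>2}$. Also $\xi'=\xi+\xi_*-\xi'_*$. Hence $\Delta\phi$ is at most $Ca$ times
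$$\varpi+\varpi_*+(\xi')^2\indc_{\xi'>2}+(\xi'_*)^2\indc_{\xi'_*>2}+(2-\pi'-\pi'_*)(1+\xi^2+\xi_*^2).$$
The first two terms contribute $O(\fe)$. The gain term of $F\indc_{\xi\le2}$ is bounded, so the next two contribute at most $C\int_{\xi>2}\xi^2dv\lesssim\fe$. For the last term, group the collisions according to the integer part $j$ of $1+|\xi|+|\xi_*|$. The gain term of this group is supported in $|v|\le Cj$ and is at most $C\min(G,j^Ne^{-j})$. This gives $C\int(1-\pi)\Phi(G)$, and proves (c).

For (b), take $\cM=M_p$, so that $\Psi=0$ for $\xi\le2$. Repeat the two cases with $\phi=\Psi$ and $c^+=\phi_1=0$, calling a velocity ordinary when $\xi\le2$.
\end{proof}

\subsection{Lines that leave a fluid region}
Let $\cG_k$ be the set of $y\in\cG$ with $S_y\ge5k/4$. On this set $g\approx1$. For $y\in\cG_k$, let $A_y=\{\delta(y,\cdot)<1/10\}$, and on each line put
$$\pi_y(s)=\int_s^{s+1}\indc_{A_y}(s')\,ds' .$$
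From now on $\Phi$ is taken in the units of $y$. In these units define
$$\cW_y=\int_{C(y,1)}\!\int\nu\Big(\indc_{A_y}(1-\pi_y)\Phi(F+G)+\big(\indc_{A_y^c}\pi_y+|\d_s\pi_y|\big)\Phi(F)\Big)dv\,dp .$$

\begin{Lem}\label{L-W}
One has $\int_{\cG_k}\cW_y\,d\mu\lesssim\cD+\cB$.
\end{Lem}

\begin{proof}
Write $A=A_y$. We have $F(s)\le e^2F(s')$ for $s\le s'\le s+2$, and
$$|\d_s\pi_y(s)|\le\int_{s+1}^{s+2}\big(|\indc_A(s')-\indc_A(s)|+|\indc_A(s')-\indc_A(s+1)|\big)ds' .$$
Therefore
$$\cW_y\lesssim\int d\ell\iint\indc_A(s)\indc_{A^c}(s')\int\Phi(f)\,dz\,ds\,ds',\qquad f=F(s')+\indc_{s<s'}G(s).$$
The integral is over the pairs with $|s-s'|\le2$ such that one of $s,s',s-1,s'-1$ corresponds to a point of $C(y,1)$. Let $p,p'$ be the points with optical times $s,s'$. In the $j$-th term of $\Phi$, call a pair \emph{deep} if $p'$ is inside the slab and $\rho(p')>e^{j^3+9N}\rho_y$. Otherwise call it \emph{shallow}.

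\smallskip\noindent\underline{\it Step 1: shallow pairs.}
Here we bound the $z$-integral by $Cj^Ce^{-j/2}$. Only lines with $|x|+|w|\lesssim j$ occur. The admissible $s$ have measure $O(1)$, because $\nu\approx1$ on $A$. If $\tau_y(\ell)<1$, all admissible pairs lie in $|t|\le10$. So the shallow pairs on $\ell$ have measure at most $C\tau_y(\ell)+C\min(1,\int_\ell f_j\,dt)$, where
$$f_j=\nu\,\indc_{A^c}\,\indc\{\rho\le e^{j^3+9N}\rho_y,\ |t|\le10,\ |x|\le Cj\},$$
extended by $0$ outside the slab. By Lemma \ref{L-X}, at the cost of a factor $j^C$, it suffices to integrate the second term over the lines with $|w|\le1$.

Take such a line, with $\tau_y(\ell)<1$. It spends a time at least $9$ in $A$ during $-20<t<-10$. Start from any of these points $p$, and follow the line until $t=10$ or until it has spent one unit of optical time in $A^c$. This takes an optical time less than $\Lambda$. The points of $A^c$ met on the way are either far from $p$ or have $\nu\lesssim1$. Those of the second kind have optical measure $O(\tau_y(\ell))$.

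Altogether, the shallow pairs contribute at most
$$C\sum_jj^Ce^{-j/2}\Big(\int_{|x|+|w|\le Cj}\tau_y(\ell)\,d\ell+\int_{A\cap C(y,Cj)}\ff(p)\,dp\Big).$$
By Lemma \ref{L-chain}, the $\mu$-integral of this is at most $C(\cA+\int\ff\,d\mu)$.

\smallskip\noindent\underline{\it Step 2: deep pairs.}
Return to the original units and put $\lambda=\log(\rho(p')/\rho_p)$. Then $\lambda\ge j^3+8N$, so the sum of the relevant $j^2$ is $O(\lambda)$. For a given pair, the admissible centers $y$ satisfy $\int|C(y,1)|^{-1}dy\lesssim1$. So it suffices to bound
\begin{equation}\label{deep}
\int d\ell\iint\lambda\int_{|v-u_p|\le C\lambda\sqrt{\theta_p}}\min(f,e^{S_p})\,dz\,ds\,ds',
\end{equation}
taken over $|s-s'|\le2$, with $p$ regular, $S_p\ge k$ and $\lambda\ge8N$.

Apply \eqref{env} at $p'$. Duhamel's formula gives $\int f\,ds\lesssim F(s')$. Hence the velocities with $\fs\ge\lambda/8N$ contribute $O(\cD)$. Where $G(s)>e^{\lambda/8N}F(s)$, the term $G(s)$ in $f$ also contributes $O(\cD)$, by \eqref{GF}. What remains of $f$ is at most
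$$Ce^{\lambda/4N}\rho(p')s_0^{-N}(1+|v-v_0|/s_0)^{-4N-10}.$$

Put $a_1=e^{S_p}s_0^N/\rho(p')$ and $a_2=\sqrt{\theta_p}/s_0$, so that $a_1a_2^N\approx e^{-\lambda}$. The remaining $z$-integral in \eqref{deep} is at most
$$Ce^{\lambda/4N}\min(1,a_1)^{1/2}\min(1,\lambda a_2)\;\rho(p')s_0^{-d}(1+|w-v_0^\flat|/s_0)^{-N-5}.$$
Distinguishing $a_1\ge1$ from $a_1<1$, we find
$$\min(1,a_1)^{1/2}\min(1,\lambda a_2)\lesssim\lambda e^{-\lambda/2N}\min(1,a_1^{-1/N}).$$
The factors involving $\lambda$ thus have a bounded product.

If $p'$ is irregular, integration in $w$ and $s$ leaves $C\rho(p')\lesssim\rho(p')\fd(p')$, which contributes $O(\cD)$. If $p'$ is regular, then $a_1\approx e^{S_p-S_{p'}}$, so $\min(1,a_1^{-1/N})\lesssim g(S_{p'})$ by \eqref{g}. By \eqref{obs}, the admissible $s$ have measure $O(\tau_{p'}(\ell))$. These points contribute $O(\cA)$ by Lemma \ref{L-chain}. Proposition \ref{P-main} concludes the proof.
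\end{proof}

\subsection{Integration by parts}
Normalize $\|\psi\|_\infty=1$. Let $\chi(S)\in[0,1]$ be smooth, with $|\chi'|\le2$, equal to $0$ for $S\le3k/2$ and to $1$ for $S\ge3k/2+1$. For $y\in\cG$, let $c_y=\chi(S)c^0$, computed with $\cM=\cM_y(p)$. It vanishes on $C(y,1)$ unless $y$ and all its neighbors belong to $\cG_k$.

\smallskip\noindent\underline{\it Step 1: reduction to the corrector.}
Let
$$Z(p)=\int_\cG\zeta_y(p)\indc_{A_y}(p)\chi(S)\,dy,$$
where $S$ is the level of $\cM_y(p)$. The centers that contribute belong to a single class, so $0\le Z\le1$.

Suppose that $p$ is calm, that $S_p>2k-2$, and that a third of $C(p,1/10)$ consists of points $y\in\cG$ with $\delta(p,y)\le1/100$. Then $Z(p)=1$. By Fubini's theorem, the other regular points with $S_p>2k-2$ have $\mu$-measure at most $C(\mu(\cU)+\cA)$. On these points, and on the irregular ones, we use Lemma \ref{L-pt}(a). Where $S_p\le2k-2$ we use part (b). This gives
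$$\iint\psi(1-Z)\,\T\Gamma(F)\,dv\,dp\le Ca(\cD+\cB).$$

To the part with the factor $Z$ we apply Lemma \ref{L-pt}(c), with $\pi=\pi_y$. The errors are controlled by \eqref{ey} and Lemma \ref{L-W}. We then remove the factor $\indc_{A_y}$, using
$$-c_y(G-F)\le Ca\Phi(F)+Ca(\sqrt G-\sqrt F)^2,\qquad\int_\cG\zeta_y\pi_y\,dy\lesssim1,$$
and Lemma \ref{L-W} again. The result is
\begin{equation}\label{red}
\iint\psi\,\T\Gamma(F)\le\int_\cG I_y\,dy+Ca(\cD+\cB),\qquad I_y=\iint\psi\zeta_y\pi_yc_y\,\T F\,dv\,dp .
\end{equation}

\noindent\underline{\it Step 2: the transport identity.}
Let $\cC_y(F)=\int_0^Fc_y$. At fixed $v$, this depends on $p$ only through $S$ and the value $\cM_y(p,v)$. The latter is constant along lines. Put
$$N_y=\pi_y\cC_y(F)-\cC_y(\cM_y),\qquad N'_y=\pi_y\d_S\cC_y(F)-\d_S\cC_y(\cM_y).$$
Since $\iint\T(\psi\zeta_yN_y)=0$,
\begin{equation}\label{ibp}
-I_y=\iint\Big(\psi N_y\T\zeta_y+\psi\zeta_yN'_y\T S+\psi\zeta_y\nu\,\d_s\pi_y\,\cC_y(F)+\zeta_yN_y\T\psi\Big).
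\end{equation}

After integration in $y$, the third term is $O(a(\cD+\cB))$ by Lemma \ref{L-W}. For $y\in\cG_k$, the fourth is at most
$$C\|\nabla_{t,x}\psi\|_\infty\,\rho_y(1+|u_y|+\sqrt{\theta_y})\lesssim\|\nabla_{t,x}\psi\|_\infty\int(1+|v|)F\indc_{F\ge e^k}(y)\,dv ,$$
because $F(y)$ is close to $M_y$.

For the first two terms we use the units of $y$, and set
$$\eps_y(p)^2=\min\big(1,\|\sqrt F-\sqrt{\cM_y}\|_2^2\big)+\int(1-\pi_y)\cM_y\,dv .$$
Outside $A_y$ we have $\eps_y^2\lesssim\varrho_y^2$. On $A_y$ we have $\eps_y^2\lesssim\varrho_y^2+\fd+\int(1-\pi_y)\Phi(F)$. Thus
\begin{equation}\label{eps}
\int_{\cG_k}d\mu(y)\int_{C(y,1)}\eps_y^2\,dp\lesssim\cD+\cB .
\end{equation}

\noindent\underline{\it Step 3: the second term.}
On the support of $c_y$, the quantity $(1+\xi^2)\sqrt F$ is $O(e^{-c|v|})$. Writing $dF=2\sqrt F\,d\sqrt F$ and using \eqref{reg}, we get
$$|\d_S\cC_y(F)-\d_S\cC_y(\tilde F)|\lesssim ae^{-(S-3k)_+/2}e^{-c|v|}\min\big(1,|\sqrt F-\sqrt{\tilde F}|\big)$$
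for all $F,\tilde F\ge0$. Moreover $|\T S|\lesssim(1+|v|)\Kn(y)$, and $ae^{-(S-3k)_+/2}\le\sqrt{ag'(S)}$ for $S\ge k$. Hence
$$\int|N'_y\T S|\,dv\lesssim\sqrt{ag'}\,\Kn(y)\,\eps_y\le\sqrt a\,\big(g'\Kn(y)^2+\eps_y^2\big).$$
By Proposition \ref{P-main} and \eqref{eps}, the second term of \eqref{ibp} contributes $O(\sqrt a(\cD+\cB))$.

\smallskip\noindent\underline{\it Step 4: the first term.}
Apply \eqref{glue} with $\mathsf V_y=\psi\int(1,w)N_y\,dv$, which is $O(a)$. The boundary term is $O(a(\cD+\cB))$ by \eqref{bdG}.

Let $y'\sim y$. On the symmetric difference of $A_y$ and $A_{y'}$ one has $1/20\le\delta(y,\cdot)\le1/5$. So $|\pi_y-\pi_{y'}|\lesssim\tau_y(\ell)$ by \eqref{obs}. Since $|\cC_{y'}|\lesssim ae^{-c|v|}$, Lemma \ref{L-chain} shows that replacing $\pi_{y'}$ by $\pi_y$ costs $O(a\cA)$ in total.

Next, interpolate linearly between $\log\cM_y$ and $\log\cM_{y'}$, and put $\alpha=|\cM_y-\cM_{y'}|$. The derivative of $\pi_y\cC(F)-\cC(\cM)$ along this path is
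$$\pi_y\dot\cC(F)-\dot\cC(\cM)-\chi(S)\Psi_S(-\sigma)\dot\cM,$$
where $\dot\cC$ is the derivative at a fixed value of the argument. The last term has integral zero against $(1,w)$, by \eqref{orth}. The primitive of $\indc_{r\le1}$ is $\min(F,e\cM)$, and $c^+$ is treated as in Step 3. This gives
$$|\dot\cC(\cM)|\lesssim a\alpha e^{-c|v|},\qquad|\dot\cC(F)-\dot\cC(\cM)|\lesssim a\alpha e^{-c|v|}\min\big(1,|\sqrt F-\sqrt\cM|\big).$$
More precisely, $|\dot\cC(\cM)|\lesssim a\alpha e^{-c|v|}\sqrt\cM$. By the Cauchy--Schwarz inequality, the remaining part of $\mathsf V_y-\mathsf V_{y'}$ is therefore $O(a\alpha(\eps_y+\alpha))$. By \eqref{ey} and \eqref{eps}, it contributes $O(a(\cD+\cB))$.

Inserting these bounds in \eqref{red} proves Theorem \ref{TH-K}. \qed

\section{Proof of Theorems \ref{TH-E} and \ref{TH-A}}\label{S-end}

\subsection{The relative energy inequality}
Let $F$ solve \eqref{BEn}. Constants may now depend on $T$ and on bounds for $\bar\rho^{\pm1}$, $\bar u$, $\bar\theta^{\pm1}$, and $k$ is large accordingly. Set
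\begin{gather*}
\fh=F\log(F/\overline M)-F+\overline M,\qquad h=\int\fh\,dv,\qquad H(t)=\int h\,dx,\\
\psi=\max\bar\theta-\bar\theta,\qquad L=\|\psi\|_\infty+\|\nabla_{t,x}(\bar\rho,\bar u,\bar\theta)\|_\infty .
\end{gather*}
The modulated functional is
$$E(t)=\iint\big(\bar\theta\fh+\psi\Gamma(F)\big)dxdv .$$
Where $F\ge e^{k/4}$, one has $\fh\gtrsim F(\log F+|v|^2)$. Hence
$$\Gamma(F)+(1+|v|)F\indc_{F\ge e^k}\lesssim\fh,\qquad\cB\lesssim H(0)+H(t_*)+e^{-ck},$$
and in particular $E\approx H$. The conservation laws and the $H$ theorem give
$$E(t_*)+\int_0^{t_*}\!\!\int\bar\theta\rho\nu\fd=E(0)+\int_0^{t_*}\!\!\iint\big(\psi\,\T\Gamma(F)+\cR\big),$$
where
$$\cR=(\fh-\Gamma(F))\,\T\bar\theta-\bar\theta(F-\overline M)\,\T\log\overline M .$$

\noindent\underline{\it Large velocities.}
The two terms $\pm F|v|^2\,w\cdot\nabla\bar\theta/2\bar\theta$ in $\cR$ cancel. So for $|v|>\sqrt k$,
$$|\cR|\lesssim L\big(|v|^2F+|v|\,|F\log F-\Gamma(F)|+|v|^3\overline M\big).$$
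For $F\ge1$, one has $|F\log F-\Gamma(F)|\lesssim kF\le\sqrt k|v|F$. For $F<1$, one has $F|\log F|\le\sqrt k|v|F+Ce^{-\sqrt k|v|/2}$. Young's inequality gives $|v|^2F\lesssim\fh+e^{-c|v|^2}$. Hence
$$\int_{|v|>\sqrt k}|\cR|\,dv\lesssim L(\sqrt k\,h+e^{-ck}).$$

\noindent\underline{\it Small velocities.}
For $|v|\le\sqrt k$, the first term of $\cR$ is $O(L\sqrt k\,\fh)$. The integral of the second is $O(L\sqrt k(1+h))$, which suffices where $h\ge c$.

Where $h<c$, we have $\rho\approx1$ and so $\rho\nu\approx1/\eps$. At irregular points the same bound is $O(L\sqrt k\,\fd)$. At regular points write $F-\overline M=(F-M_p)+(M_p-\overline M)$. By Lemma \ref{L-stab}, the first part contributes $O(L(\sqrt\fd+k^{3/2}\fd))$. The Euler system says that $\T\log\overline M$ is orthogonal to $\cK$ in $L^2(\overline Mdv)$. So the second part contributes at most
$$CL\big(\dist(M_p,\overline M)^2+e^{-ck}\big)\lesssim L(h+\fd+e^{-ck}).$$

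Together with Theorem \ref{TH-K}, these bounds give, for every $t_*\le T$,
\begin{equation}\label{REI}
\begin{aligned}
E(t_*)+c\cD\le E(0)+CL\Big(&\frac{\cD+H(0)+H(t_*)}{\sqrt k}+k^{3/2}\eps\cD+\sqrt{\eps\cD}\\
&+e^{-ck}+\sqrt k\int_0^{t_*}H\,dt\Big).
\end{aligned}
\end{equation}
The constants do not depend on $n$.

\subsection{The Euler limit}
Take $k=C\log(1/\gamma)$, so that $e^{-ck}\le\gamma$. Since $\eps\le\gamma$, both $k^{-1/2}$ and $k^{3/2}\eps$ are small when $\gamma$ is. We absorb the terms in $\cD$ and $H(t_*)$, and \eqref{REI} becomes
$$H(t_*)\le C(H(0)+\gamma)+C\sqrt k\int_0^{t_*}H\,dt .$$
Apply Gronwall's lemma and let $n\to\infty$. The initial relative entropies converge, and the relative entropy is weakly lower semicontinuous. This proves Theorem \ref{TH-E}. \qed

\subsection{The acoustic limit}
Write $\delta=\delta_\eps$. Let $(\tilde\rho,\tilde u,\tilde\theta)$ be any smooth solution of \eqref{acou}, and put $q=\tilde\rho+\tilde u\cdot v+\frac12\tilde\theta(|v|^2-N)$. By the classical theory of symmetric hyperbolic systems \cite{Ma}, for small $\delta$ the system \eqref{Euler} has a solution on $[0,T]$ equal to $(1,0,1)+\delta(\tilde\rho,\tilde u,\tilde\theta)+O(\delta^2)$ in $C^1$. For this solution $L=O(\delta)$ and $E=(1+O(\delta))H$.

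Take $k=C\log(1/\delta)$ in \eqref{REI}, apply Gronwall's lemma, and let $n\to\infty$. We get
$$H(F_\eps(t)|\overline M(t))\le H(F^{in}_\eps|\overline M(0))+o(\delta^2).$$
Now use the identity
$$H(F|\overline M)=H(F|M)+H(M|\overline M)-\iint(F-M)\log(\overline M/M).$$
Here $H(M|\overline M)=\frac12\delta^2\iint q^2M+o(\delta^2)$, and $\iint q^2M$ is conserved by \eqref{acou}. Also $\log(\overline M/M)=\delta q+O(\delta^2(1+|v|^2))$. The entropy inequality and Young's inequality give $\iint(1+|v|^2)|F_\eps-M|=O(\delta)$. Therefore
$$\limsup_{\eps\to0}\frac1\delta\Big(\iint(F^{in}_\eps-M)q(0)-\iint(F_\eps(t)-M)q(t)\Big)\le\sup_\eps\frac{H(F_\eps^{in}|M)}{\delta^2}.$$
The right-hand side does not depend on $q$. Replacing $q$ by arbitrary real multiples of itself, we see that the expression on the left tends to $0$. In other words,
$$\int\big(\rho_\eps\tilde\rho+u_\eps\cdot\tilde u+\tfrac N2\theta_\eps\tilde\theta\big)dx$$
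is asymptotically independent of $t$. The acoustic group is unitary for this scalar product, and Theorem \ref{TH-A} follows. \qed

\appendix

\section{A nonlocal Korn inequality}

Let $Q$ be the unit cylinder, and let $\cP$ be the set of pairs in $Q^2$ with $|t-t'|>1/2$. For $q\in\cK$, let $|q|_w$ be the $L^2$ norm of $q(w,\cdot)$ on $\{|z|\le1\}$.

\begin{Lem}\label{L-Korn}
If $f\in L^2(Q;\cK)$ is orthogonal to the Killing fields, then
$$\|f\|_2^2\lesssim\iint_\cP|f(p)-f(p')|_w^2\,dp\,dp',\qquad w=\frac{x-x'}{t-t'} .$$
\end{Lem}

\begin{proof}
Expand the square. For each $p$, the velocities $w$ fill a ball of fixed radius, with density bounded below. So the diagonal terms form a coercive quadratic form. The cross term has a bounded kernel and is compact. By the Fredholm alternative, it suffices to identify the null space.

An element $f$ of the null space is constant along almost every line that crosses $Q$ from $t=-1$ to $t=1$. Near each point, $\T f$ therefore vanishes for an open set of $v$. Since $\T f$ is a polynomial in $v$, it vanishes identically, and $f$ is a Killing field.
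\end{proof}

\section{Comparison of projections}

The next lemma is a form of the energy method for projections; see Mattila \cite{Mat}. Let $X_wf(x)=\int f(t,x+tw)\,dt$.

\begin{Lem}\label{L-X}
Let $f$ be integrable and supported in $|t|\le10$, with $0\le f\le B$ and $B\ge2$. For every $w_0\in\bR^d$,
$$\int\min(1,X_{w_0}f)\,dx\lesssim(1+|w_0|)^d\log B\int_{|w|\le1}\!\int\min(1,X_wf)\,dx\,dw .$$
\end{Lem}

\begin{proof}
Let $f_0(t,x)=f(t,x)/\max(1,X_{w_0}f(x-tw_0))$. The left-hand side equals $\|f_0\|_1$. The mass of $f_0$ in a cylinder of radius $r$ is at most $C\min(Br^{d+1},(1+|w_0|)^dr^d)$. Summing over dyadic values of $r$, we get
$$\avg_{|w|\le1}\|X_wf_0\|_2^2\lesssim\int f_0(p)\int_{|x|\le|t|\le20}\frac{f_0(p+(t,x))}{|t|^d}\,dt\,dx\,dp\le B'\|f_0\|_1,$$
where $B'=C(1+|w_0|)^d\log B$. For $0<\lambda\le1$, one has $\min(1,X_wf)\ge\lambda X_wf_0-\lambda^2(X_wf_0)^2$. Integrate this inequality with $\lambda=c/B'$.
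\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N. J. Alves, \emph{From nonisothermal BGK to Euler Maxwellians via relative entropy}, arXiv:2603.25487.

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II}, Comm. Pure Appl. Math. 46 (1993), 667--753.

\bibitem{BV} F. Berthelin, A. Vasseur, \emph{From kinetic equations to multidimensional isentropic gas dynamics before shocks}, SIAM J. Math. Anal. 36 (2005), 1807--1835.

\bibitem{BF} J. B\v rezina, E. Feireisl, \emph{Measure-valued solutions to the complete Euler system}, J. Math. Soc. Japan 70 (2018), 1227--1245.

\bibitem{Ca} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{DV} L. Desvillettes, C. Villani, \emph{On a variant of Korn's inequality arising in statistical mechanics}, ESAIM Control Optim. Calc. Var. 8 (2002), 603--619.

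\bibitem{DPL} R. J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{GL} F. Golse, C. D. Levermore, \emph{Stokes--Fourier and acoustic limits for the Boltzmann equation: convergence proofs}, Comm. Pure Appl. Math. 55 (2002), 336--393.

\bibitem{GSR1} F. Golse, L. Saint-Raymond, \emph{The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels}, Invent. Math. 155 (2004), 81--161.

\bibitem{GSR2} F. Golse, L. Saint-Raymond, \emph{The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009), 508--552.

\bibitem{Gr} H. Grad, \emph{Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics (Paris, 1962), vol. I, Academic Press, 1963, 26--59.

\bibitem{GJJ} Y. Guo, J. Jang, N. Jiang, \emph{Acoustic limit for the Boltzmann equation in optimal scaling}, Comm. Pure Appl. Math. 63 (2010), 337--361.

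\bibitem{JLM} N. Jiang, C. D. Levermore, N. Masmoudi, \emph{Remarks on the acoustic limit for the Boltzmann equation}, Comm. Partial Differential Equations 35 (2010), 1590--1609.

\bibitem{Kac} M. Kac, \emph{On a characterization of the normal distribution}, Amer. J. Math. 61 (1939), 726--728.

\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications I}, J. Math. Kyoto Univ. 34 (1994), 391--427.

\bibitem{Ma} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{Mat} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990), 185--198.

\bibitem{Ni} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation}, Comm. Math. Phys. 61 (1978), 119--148.

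\bibitem{SR1} L. Saint-Raymond, \emph{Convergence of solutions to the Boltzmann equation in the incompressible Euler limit}, Arch. Ration. Mech. Anal. 166 (2003), 47--80.

\bibitem{SR2} L. Saint-Raymond, \emph{Hydrodynamic Limits of the Boltzmann Equation}, Lecture Notes in Math. 1971, Springer, 2009.

\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.

\end{thebibliography}

\end{document}
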